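\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ques}{Question}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]}{\end{proof}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\textup{\textsf{d}}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}

\title{Shortcuts in cycles, small cancellation and the CAT(0) dimension of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

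\begin{document}

\maketitle

\begin{abstract}
We show that the CAT(0) dimension of a group cannot be bounded in terms of its geometric dimension. For every $d$, we construct a finitely presented $C'(1/6)$ group that fixes a point whenever it acts on a complete CAT(0) space of dimension at most $d$. These groups are torsion-free, hyperbolic, cocompactly cubulated and of geometric dimension two. Our strategy adapts a construction of Abbott and Zbinden, who build relators out of the shortcuts that long cycles have in hyperbolic spaces, to CAT(0) spaces, where a shortcut gains only a constant factor.

We also obtain a single finitely generated $C'(1/6)$ group that fixes a point in every complete CAT(0) space of finite dimension on which it acts.
\end{abstract}

\section{Introduction}

Small cancellation theory and CAT(0) geometry give two ways of saying that a group is non-positively curved, one combinatorial and one metric. Both produce aspherical spaces. The presentation complex of a $C'(1/6)$ presentation without proper powers is aspherical, and so is the quotient of a CAT(0) space by a free and proper action. Moreover, Wise showed that every finitely presented $C'(1/6)$ group acts geometrically on a CAT(0) cube complex \cite{Wis04}. His complexes can have large dimension, although the presentation complex has dimension two.

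This difference is measured by two invariants. The \emph{geometric dimension} of a group $G$ is the least dimension of a $K(G,1)$. Its \emph{CAT(0) dimension} is the least dimension of a CAT(0) space on which $G$ acts geometrically. Bridson \cite{Bri01} and Brady and Crisp \cite{BC02} found groups of geometric dimension two and CAT(0) dimension three. Brady and Crisp later found two-dimensional hyperbolic groups that do not act properly on any proper CAT(0) space of dimension two \cite{BC07}. In the other direction, Brown, following a suggestion of Gromov, constructed two-dimensional CAT($-1$) structures for \emph{uniform} $C'(1/6)$ presentations, in which every piece is short compared to the shortest relator \cite{Bro16}. These results leave the following open.

\begin{ques}\label{ques:gap}
Is the CAT(0) dimension of a CAT(0) group bounded in terms of its geometric dimension? Does every finitely presented $C'(1/6)$ group have CAT(0) dimension at most two?
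\end{ques}

We answer both parts negatively. Say that a group has \emph{property $(F_d)$} if each of its isometric actions on a complete CAT(0) space of dimension at most $d$ has a global fixed point.

\begin{thm}\label{thm:main}
For every $0<\lambda\leq 1/6$, there are a finite set $S$ and words $r_1,r_2,\ldots$ over $S^{\pm1}$ such that the following hold.
\begin{enumerate}[(1)]
\item The presentation $G=\langle S\mid r_1,r_2,\ldots\rangle$ satisfies the $C'(\lambda)$ condition, and no $r_i$ is a proper power.
\item For every $d$, there exists $n$ such that $G_n=\langle S\mid r_1,\ldots,r_n\rangle$ has property $(F_d)$.
\item The group $G$ has property $(F_d)$ for all $d$.
\end{enumerate}
\end{thm}

Property $(F_d)$ places no condition on the action, which need not be proper, cocompact or semi-simple. The space need not be locally compact or polyhedral. Hence the next corollary also holds for the variants of CAT(0) dimension that are defined using proper or semi-simple actions.

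\begin{cor}\label{cor:gap}
For every $d$, there is a torsion-free hyperbolic $C'(1/6)$ group of geometric dimension two whose CAT(0) dimension is finite and larger than $d$.
\end{cor}

As far as we know, no $C'(1/6)$ group was previously shown to have CAT(0) dimension larger than two, and no CAT(0) group of geometric dimension two was shown to have CAT(0) dimension larger than three. The restriction to finite dimension in Theorem~\ref{thm:main}(3) is necessary, since $G$ acts properly on an infinite-dimensional CAT(0) cube complex \cite{AO15}.

The closest earlier results concern cube complexes. Pride constructed small cancellation groups with property (FA) \cite{Pri83}. Jankiewicz constructed, for every $d$, a finitely presented $C'(1/6)$ group with no proper action on a $d$--dimensional CAT(0) cube complex \cite{Jan20}, and Munro proved a fixed point theorem for actions of random groups on such complexes \cite{Mun24}. Restrictions on cubical actions do not extend to general CAT(0) spaces: random groups of small density are uniformly $C'(1/6)$, so by Brown's theorem they have CAT(0) dimension two. Hyperbolic groups with fixed point properties for all complexes of a given dimension appear in \cite{ABJLMS09}. Those groups are generated by finite subgroups and come from high-dimensional simplices of groups.

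\subsection{Connections to actions on hyperbolic spaces}

Our construction is modeled on the one that Abbott and Zbinden use to obtain a Morse local-to-global group with a Morse element and no loxodromic element in any action on a hyperbolic space \cite[Theorem~1.7 and Section~4.4]{AZ26}. Their idea is the following. In any action on a hyperbolic space, a long relator traces out a cycle, and some subword of definite proportion has endpoints that are very close. One does not know which subword this is, so one adds a relator for every candidate. The new relator writes a prescribed element as a product of boundedly many copies of the candidate, separated by short markers. The prescribed element then has small displacement in every action.

Cycles in CAT(0) spaces also have shortcuts, but a round circle shows that one can gain only a constant factor. We use this in the following form.

\begin{lem}[Key lemma]\label{lem:key}
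Let $K\geq 3$ and $\theta=\sqrt{1-1/(4K^2)}$. For any points $p_i$, $i\in\Z/K$, of a CAT(0) space,
\[
\sum_i \dist(p_i,p_{i+2})^2\leq (2\theta)^2\sum_i\dist(p_i,p_{i+1})^2.
\]
\end{lem}

Lemma~\ref{lem:key} is a weak version of Gromov's Wirtinger inequalities \cite{Gro01}, and we include a short proof. Since the gain is small, we iterate it: the subwords of the relators of one level become the sides of the relators of the next. We also average over all candidates instead of selecting one, as is done in fixed point theorems for random groups \cite{Gro03}. The result is an exponentially large supply of words whose displacement is sublinear on average. Further relators, of the kind used in \cite{AZ26}, transfer this bound to prescribed elements.

The group in \cite{AZ26} satisfies only a graded small cancellation condition, which allows every element to be prescribed. Under the classical condition, a prescribed word cannot contain a large part of a relator. We therefore obtain sublinear orbits only for certain subgroups of $G$. In finite dimension this suffices, because of the following.

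\begin{prop}\label{prop:sublinear}
If a finitely generated group acts with sublinear orbits on a complete CAT(0) space of finite dimension, then the action has almost fixed points.
\end{prop}

Proposition~\ref{prop:sublinear} is close to theorems of Izeki \cite{Ize23} and Izeki and Karlsson \cite{IK24} on actions with vanishing rate of escape, and to results of Breuillard and Fujiwara on joint displacement \cite{BF21}. We give a direct proof by induction on the dimension. We then pass from the subgroups to $G$ using Helly's theorem, in the spirit of \cite{Far09}, and from $G$ to $G_n$ by a standard compactness argument \cite{Sha00, Gro03}.

\subsection{Further directions}

The compactness argument gives no estimate for $n$ in terms of $d$.

\begin{ques}
How fast can the CAT(0) dimension of a $C'(1/6)$ group grow with the length of its presentation?
\end{ques}

Bridson's example in \cite{Bri01} has a subgroup of index two whose CAT(0) dimension is two. Our argument does not apply uniformly to all subgroups of finite index.

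\begin{ques}
Does every finitely presented $C'(1/6)$ group have a finite-index subgroup of CAT(0) dimension at most two?
\end{ques}

\paragraph{Outline.}
Section~\ref{sec:prelim} collects the background we need. Proposition~\ref{prop:sublinear} is proved in Section~\ref{sec:sublinear}. In Section~\ref{sec:group}, we prove the key lemma, define the presentation, check the small cancellation condition and estimate displacements. Theorem~\ref{thm:main} and Corollary~\ref{cor:gap} are deduced in Section~\ref{sec:fixed}.

\section{Preliminaries}\label{sec:prelim}

All spaces are non-empty and all actions are by isometries. Suppose a group $H$ with finite generating set $T$ acts on a metric space $X$, and write
\[
D_T(x)=\max_{s\in T}\dist(x,sx).
\]
The action has \emph{almost fixed points} if $\inf_X D_T=0$. It has \emph{sublinear orbits} if $\max\{\dist(x,hx)\mid \abs{h}_T\leq n\}=o(n)$. Neither notion depends on $T$ or on $x$.

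\subsection{Small cancellation}

Consider a family of cyclically reduced words, called relators. An \emph{occurrence} of a word $p$ consists of a relator $r$, a sign, and a starting position in the cyclic word $r^{\pm1}$, such that the corresponding cyclic shift begins with $p$. A word with two different occurrences is a \emph{piece}. We say that the family satisfies $C'(\lambda)$ if $\abs{p}<\lambda\abs{r}$ whenever a piece $p$ occurs in $r^{\pm1}$. This implies the usual $C'(\lambda)$ condition, and it also excludes proper powers and repeated relators. The inverse of a piece is a piece, so it is enough to check occurrences in $r$ itself.

A finite presentation satisfying $C'(1/6)$ in this sense defines a torsion-free hyperbolic group, and its presentation complex is aspherical. If all relators have length more than two, then the generators are non-trivial. These facts are classical; see \cite[Chapter~V]{LS77} and \cite{CCH81, Gro87}. By \cite{Wis04}, the group acts properly and cocompactly on a CAT(0) cube complex.

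\subsection{CAT(0) spaces and ultralimits}

Let $X$ be a complete CAT(0) space. We use the following standard facts; see \cite[Part~II]{BH99}.
\begin{enumerate}[(C1)]
\item If $p\in[y,q]$ and $\dist(y,p)=\tau\,\dist(y,q)$, then for all $z\in X$,
\[
\dist(z,p)^2\leq(1-\tau)\dist(z,y)^2+\tau\,\dist(z,q)^2-\tau(1-\tau)\dist(y,q)^2.
\]
\item For every isometry $h$, the function $x\mapsto\dist(x,hx)$ is convex. It does not increase under closest point projection to an $h$--invariant closed convex subset.
\item A decreasing sequence of non-empty bounded closed convex sets has non-empty intersection.
\item The union of all lines parallel to a given line is closed and convex, and it splits isometrically as $Y\times\R$, the lines being the sets $\{y\}\times\R$.
\end{enumerate}

Fix a non-principal ultrafilter $\omega$. The ultralimit of pointed CAT(0) spaces $(X_n,o_n)$ is a complete CAT(0) space. If $H=\langle T\rangle$ acts on each $X_n$ and $D_T(o_n)$ is bounded, then $H$ acts on the ultralimit, and $D_T(y)=\lim_\omega D_T(y_n)$ for every point $y=(y_n)$. In particular, a lower bound for $D_T$ that holds on all $X_n$ also holds on the ultralimit.

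\subsection{Dimension}

The \emph{dimension} of a complete CAT($\kappa$) space $X$ is the supremum of the topological dimensions of its compact subsets. For a polyhedral complex, this is the usual dimension. We write $\Sigma_xX$ for the completed space of directions at $x$, which is CAT(1).
\begin{enumerate}[(D1)]
\item If $\Sigma_xX$ is non-empty, then $\dim X\geq 1+\dim\Sigma_xX$. If $1\leq\dim X=k<\infty$, then some $\Sigma_xX$ contains an isometric copy of the round sphere $S^{k-1}$ \cite[Theorems~A and~B]{Kle99}.
\item An ultralimit of complete CAT(0) spaces of dimension at most $d$ has dimension at most $d$. Indeed, by \cite[Theorem~1.3]{CL10}, for $d\geq1$ this dimension bound is equivalent to the inequality $\operatorname{rad}(Y)\leq\sqrt{d/(2d+2)}\operatorname{diam}(Y)$ for all bounded subsets $Y$, and the inequality passes to ultralimits.
\item (Helly's theorem.) In a complete CAT(0) space of dimension at most $d$, finitely many closed convex sets have a common point provided that any $d+1$ of them do \cite{Kle99, Iva14}.
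\end{enumerate}

The next lemma is well known. We include the proof for completeness.

\begin{lem}\label{lem:rescale}
Let $S$ be finite. Suppose that, for each $n$, the free group $F(S)$ acts without a fixed point on a complete CAT(0) space $X_n$ of dimension at most $d$. Then $F(S)$ acts without almost fixed points on a complete CAT(0) space $X$ of dimension at most $d$, in such a way that every word acting trivially on all but finitely many $X_n$ acts trivially on $X$.
\end{lem}

\begin{proof}
There is a point $o_n\in X_n$ such that $D_S(y)\geq D_S(o_n)/2$ whenever $\dist(o_n,y)\leq nD_S(o_n)$. Otherwise we could choose points $x_0,x_1,\ldots$ with $D_S(x_{k+1})<D_S(x_k)/2$ and $\dist(x_k,x_{k+1})\leq nD_S(x_k)$. They would form a Cauchy sequence, whose limit would be a fixed point.

Rescale $X_n$ so that $D_S(o_n)=1$, and let $X$ be the ultralimit of $(X_n,o_n)$. Then $D_S\geq1/2$ on $X$, and $\dim X\leq d$ by (D2). The statement about words is immediate.
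\end{proof}

\section{Sublinear orbits in finite dimension}\label{sec:sublinear}

This section contains the proof of Proposition~\ref{prop:sublinear}. Given an action with sublinear orbits, we pass to an ultralimit and find an invariant convex subset of smaller dimension. Section~\ref{sec:drop} gives a criterion for the dimension to drop, and Section~\ref{sec:induction} carries out the induction.

\subsection{Transverse directions lower the dimension}\label{sec:drop}

\begin{lem}\label{lem:drop}
Let $X$ be a complete CAT(0) space of dimension at most $d$, and let $C\subseteq X$ be non-empty, closed and convex. Suppose that for every $y\in C$ there is a point $p\neq y$ of $X$ such that $\angle_y(p,z)\leq\pi/2$ for all $z\in C\setminus\{y\}$. Then $\dim C\leq d-1$.
\end{lem}

\begin{proof}
Let $k=\dim C$. The space $X$ is not a point, so $d\geq1$ and we may assume that $k\geq1$. By (D1), there are $y\in C$ and a round sphere $S^{k-1}\subseteq\Sigma_yC\subseteq\Sigma_yX$. Let $u\in\Sigma_yX$ be the direction of the point $p$ given by the hypothesis. Every $v\in S^{k-1}$ is within $\pi/2$ of $u$. So is its antipode $-v$, and hence both distances equal $\pi/2$.

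Send $v\in S^{k-1}$ to the direction at $u$ of the geodesic from $u$ to $v$. By CAT(1) comparison, this map $S^{k-1}\to\Sigma_u\Sigma_yX$ is $1$--Lipschitz. The path from $v$ through $u$ to $-v$ is a geodesic, so $\angle_u(v,-v)=\pi$. For all $v,v'\in S^{k-1}$ we obtain
\[
\pi\leq\angle_u(v,v')+\angle_u(v',-v)\leq\dist(v,v')+\dist(v',-v)=\pi.
\]
Thus the map is an isometric embedding, and $\dim\Sigma_u\Sigma_yX\geq k-1$. Applying (D1) twice gives $d\geq k+1$.
\end{proof}

\subsection{Sublinear orbits imply almost fixed points}\label{sec:induction}

\begin{proof}[Proof of Proposition~\ref{prop:sublinear}]
Let $H=\langle T\rangle$ act on $X$ with sublinear orbits. We induct on an upper bound $d$ for $\dim X$. If $d=0$, then $X$ is a point. Let $d\geq1$, and suppose for a contradiction that $D_T\geq\delta>0$ on $X$. Fix $x\in X$. Its orbit is unbounded, since otherwise the circumcenter of the orbit would be fixed.

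Call a point $y$ of an $H$--space \emph{dominated} if $\dist(y,hy)\leq\dist(x,hx)$ for all $h\in H$. It suffices to find a complete CAT(0) $H$--space $C$ of dimension at most $d-1$ that contains a dominated point and on which $D_T\geq\delta$. Such an action has sublinear orbits, so it contradicts the induction hypothesis.

For $n\geq1$, define
\[
\Phi_n(y)=\sup_{h\in H}\Big(\dist(y,hx)-\frac{\abs{h}_T}{n}\Big).
\]
The supremum is finite because orbits are sublinear. The function $\Phi_n$ is convex and $1$--Lipschitz, and $\abs{\Phi_n(sy)-\Phi_n(y)}\leq1/n$ for $s\in T$. Since the orbit of $x$ is unbounded, $\Phi_n(x)\to\infty$.

Let $X_1$ be the ultralimit of the constant sequence $(X,x)$, and denote its base point again by $x$. Then $\dim X_1\leq d$, and $D_T\geq\delta$ on $X_1$. The formula
\[
\Psi(y)=\lim\nolimits_\omega\big(\Phi_n(y_n)-\Phi_n(x)\big),\qquad y=(y_n),
\]
defines a convex, $1$--Lipschitz and $H$--invariant function on $X_1$.

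\begin{claim}\label{claim:transverse}
For every $y\in X_1$, there is $p\in X_1$ with $\dist(y,p)=1$ such that $\angle_y(p,z)\leq\pi/2$ for all $z\neq y$ with $\Psi(z)=\Psi(y)$.
\end{claim}

\begin{claimproof}
Write $y=(y_n)$. Choose $h_n\in H$ attaining the supremum in $\Phi_n(y_n)$ up to $1/n$, and let $q_n=h_nx$ and $R_n=\dist(y_n,q_n)$. We have $R_n\geq\Phi_n(x)-\dist(x,y_n)-1/n$, so $R_n\to\infty$. For large $n$, let $p_n\in[y_n,q_n]$ be at distance $1$ from $y_n$, and set $p=(p_n)$.

Let $z=(z_n)$ satisfy $\Psi(z)=\Psi(y)$. By the choice of $h_n$,
\[
\dist(z_n,q_n)\leq\Phi_n(z_n)+\frac{\abs{h_n}_T}{n}\leq R_n+\eps_n,
\]
where $\eps_n=\abs{\Phi_n(z_n)-\Phi_n(y_n)}+1/n$ has $\omega$--limit zero. Using (C1) with $\tau=1/R_n$, we get
\[
\dist(z_n,p_n)^2\leq\dist(z_n,y_n)^2+1+2\eps_n+\frac{\eps_n^2}{R_n}.
\]
Hence $\dist(z,p)^2\leq\dist(z,y)^2+\dist(y,p)^2$. The comparison angle at $y$ is therefore at most $\pi/2$, and so is $\angle_y(p,z)$.
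\end{claimproof}

Choose numbers $c_m>\inf\Psi$ decreasing to $\inf\Psi\in[-\infty,\infty)$. The sets $C_m=\{\Psi\leq c_m\}$ are non-empty, closed, convex and $H$--invariant. Let $x_m$ be the projection of $x$ to $C_m$. By (C2), each $x_m$ is dominated. The distances $\dist(x,x_m)$ are non-decreasing, which leaves two cases.

\smallskip
\noindent\textbf{Case 1: $\dist(x,x_m)$ is bounded.}
By (C3), the set $C=\bigcap_mC_m$ is non-empty. It is closed, convex and $H$--invariant, and $\Psi$ is constant on it. Claim~\ref{claim:transverse} and Lemma~\ref{lem:drop} give $\dim C\leq d-1$. The projection of $x$ to $C$ is dominated, so $C$ is as required.

\smallskip
\noindent\textbf{Case 2: $\dist(x,x_m)\to\infty$.}
By (C2), all points of $[x,x_m]$ are dominated. Let $X_2$ be the ultralimit of copies of $X_1$ based at the midpoints of these segments. Then $H$ acts on $X_2$, we have $\dim X_2\leq d$, and $D_T\geq\delta$ on $X_2$. The segments converge to a line $\gamma$ consisting of dominated points. Thus $\dist(\gamma(\cdot),h\gamma(\cdot))$ is bounded for each $h\in H$, so $h\gamma$ is parallel to $\gamma$ and has the same orientation.

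It follows that $H$ preserves the set $Y\times\R$ from (C4) and acts on the second factor by translations. Let $\tau\colon H\to\R$ be the corresponding homomorphism. For all $k\geq1$, we have $k\abs{\tau(h)}\leq\dist(x,h^kx)=o(k)$, and so $\tau=0$. Hence $C=Y\times\{0\}$ is $H$--invariant. It meets $\gamma$, so it contains a dominated point. Lemma~\ref{lem:drop}, applied with the direction of the $\R$--factor, gives $\dim C\leq d-1$. Again $C$ is as required.
\end{proof}

\section{A small cancellation group with fixed points in all finite dimensions}\label{sec:group}

We now construct the group $G$ of Theorem~\ref{thm:main}. It has three families of relators. The first uses Lemma~\ref{lem:key} to produce many words of small displacement. The second transfers this estimate to certain subgroups $H_T$. The third ensures that, for each $d$, the group $G$ is generated by elements any $d+1$ of which lie in one of the $H_T$.

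\subsection{Shortcuts in cycles}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $P=\sum_i\dist(p_i,p_{i+1})^2$ and $Q=\frac14\sum_i\dist(p_{i-1},p_{i+1})^2$. We may assume that $P>0$, and we must show that $Q\leq\theta^2P$. Let $m_i$ be the midpoint of $[p_{i-1},p_{i+1}]$. Apply (C1) to $m_i$ with $z=p_i$, and sum over $i$, to obtain
\begin{equation}\label{eq:mid1}
\sum_i\dist(p_i,m_i)^2\leq P-Q.
\end{equation}
Doing the same with $z=p_0$ gives
\begin{equation}\label{eq:mid2}
Q\leq\sum_i\big(\dist(p_0,p_i)^2-\dist(p_0,m_i)^2\big).
\end{equation}
The polygon has length at most $\sqrt{KP}$. Hence all the $p_i$, and by convexity of balls all the $m_i$, lie within $\frac12\sqrt{KP}$ of $p_0$. By \eqref{eq:mid2}, the Cauchy--Schwarz inequality and \eqref{eq:mid1},
\[
Q\leq\sqrt{KP}\sum_i\dist(p_i,m_i)\leq K\sqrt{P(P-Q)}.
\]
If $Q\geq P/2$, this yields $P-Q\geq P/(4K^2)$. If $Q<P/2$, the same inequality is clear.
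\end{proof}

\subsection{Construction of the presentation}

Fix $0<\lambda\leq1/6$ and an even integer $K>17/\lambda$. Let
\[
S=\{a,b,t\}\cup\{c_{i,\xi}\mid i\in\Z/K,\ \xi\in\Z/5\}.
\]
A \emph{run} of a word, or of a cyclic word, is a maximal subword that is a positive power of $t$.

\paragraph{The words $u_j$.}
For $j\geq0$, let $\Lambda_j=(\Z/5)^{2^j}$, and identify $\Lambda_{j+1}$ with $\Lambda_j\times\Lambda_j$. For $i\in\Z/K$, define words inductively by
\[
u_0(i,\xi)=c_{i,\xi},\qquad u_{j+1}(i,(\xi,\xi'))=u_j(i,\xi)\,t^{2j+1}\,u_j(i+1,\xi').
\]
The following properties hold by induction.
\begin{enumerate}[(U1)]
\item The word $u_j(i,\xi)$ is positive, and it begins and ends with a $c$--letter. Its length $\ell_j$ depends only on $j$, and $\ell_j\geq2^j\geq j+1$.
\item The word $u_j(i,\xi)$ determines $i$ and $\xi$. Indeed, $i$ is the first index of its first letter, and $\xi$ lists the second indices of its $c$--letters in order.
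\item Every run of $u_j(i,\xi)$ has odd length at most $2j-1$.
\end{enumerate}

\paragraph{The subgroups $H_T$.}
For $k\geq1$, let $y_k=b^kab^{-k}$. For $d\geq1$, let
\[
N_d=Kd\qquad\text{and}\qquad I_d=\{d,2d,\ldots,N_dd\}.
\]

\begin{defn}
A set $T$ is \emph{admissible} if $T\subseteq I_d$ and $\abs{T}=d+1$ for some $d\geq1$. We write $H_T$ for the subgroup of $F(a,b)$ generated by $\{y_k\mid k\in T\}$. We write $\mc W$ for the set of non-trivial reduced words that represent an element of $H_T$ for some admissible $T$.
\end{defn}

The set $\mc W$ is closed under inversion. The \emph{height} of a letter $a^{\pm1}$ in a word is the exponent sum of $b$ in the prefix preceding it. Free reduction does not change the heights of the surviving letters. Consequently, in a reduced word representing an element of $H_T$, all heights belong to $T$.

For each $j$, fix an injection $\iota_j$ from the set of words over $\{a^{\pm1},b^{\pm1}\}$ of length at most $2^j$ into $\Lambda_j$. One is obtained by padding words to length $2^j$ with a fifth symbol.

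Finally, choose integers $E_d$ with
\[
E_d\geq\max\{(N_d+1)d+1,\ \abs{S}N_d\}\qquad\text{and}\qquad E_{d+1}>2E_d,
\]
and pairwise distinct integers $e(d,s,k)\in[E_d,2E_d]$ for $s\in S$ and $1\leq k\leq N_d$.

\paragraph{The relators.}
Given $\xi,\xi'\in\Lambda_j$, write $\xi_i=\xi$ for even $i$ and $\xi_i=\xi'$ for odd $i$. This is well defined for $i\in\Z/K$, as $K$ is even.
\begin{enumerate}[(R1)]
\item For $j\geq0$ and $\xi,\xi'\in\Lambda_j$, take the \emph{cycle relator} of level $j$
\[
\prod_{i=0}^{K-1}\big(u_j(i,\xi_i)\,t^{2j+1}\big).
\]
\item For $j\geq0$, $w\in\mc W$ with $\abs{w}\leq2^j$, and $\xi\in\Lambda_j$, set $\xi'=\xi+\iota_j(w)$ and take the \emph{transfer relator} of level $j$
\[
w\,t^{2j+2}\prod_{i=0}^{K-1}\big(u_j(i,\xi_i)\,t^{2j+2}\big).
\]
\item For $d\geq1$ and $s\in S$, write $N=N_d$ and $e_k=e(d,s,k)$, and let $z_s$ be the reduced form of $b^{-Nd}s^{-1}b^d$. Take the \emph{generating relator}
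\[
a^{e_1}b^da^{e_2}b^d\cdots b^da^{e_N}z_s.
\]
\end{enumerate}
The word $z_s$ is non-empty and begins and ends with a letter $b^{\pm1}$. Hence all relators are cyclically reduced. Enumerate them as $r_1,r_2,\ldots$, and let $G=\langle S\mid r_1,r_2,\ldots\rangle$. The generating relators, which are of the type used in the Rips construction \cite{Rip82}, say that
\begin{equation}\label{eq:generate}
s=y_d^{\,e(d,s,1)}\,y_{2d}^{\,e(d,s,2)}\cdots y_{N_dd}^{\,e(d,s,N_d)}\qquad\text{in $G$, for all $s\in S$ and $d\geq1$.}
\end{equation}

\subsection{The small cancellation condition}

\begin{prop}\label{prop:sc}
The relators \textup{(R1)--(R3)} satisfy the $C'(\lambda)$ condition.
\end{prop}

\begin{proof}
Let $p$ be a piece that occurs in a relator $r$, and fix a second occurrence of $p$, in a relator $r'$ or its inverse.

Suppose first that $r$ is a cycle or transfer relator of level $j$. We call the displayed subwords $u_j(i,\xi_i)$ and $w$ the \emph{items} of $r$, and the runs between them its \emph{separators}.

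\begin{claim}\label{claim:items}
The piece $p$ meets at most five items of $r$.
\end{claim}

\begin{claimproof}
Suppose not. Then $p$ contains five consecutive separators, together with the letters on both sides of each. These separators are therefore runs in both occurrences of $p$. They enclose four items, at most one of which is $w$. In particular, $p$ contains at least three positive $c$--letters. A generating relator or its inverse has at most one letter outside $\{a^{\pm1},b^{\pm1}\}$, and the inverses of the other relators have no positive $c$--letter. Thus the second occurrence is in $r'$ itself, and $r'$ is a cycle or transfer relator.

We next show that $r'$ has the same type and level as $r$. If $r$ is a transfer relator, this holds because, by (U3), runs of length $2j+2$ occur only as separators of transfer relators of level $j$. If $r$ is a cycle relator, then $p$ contains two runs of length $2j+1$ with only shorter runs between them. Relators of level less than $j$, and transfer relators of level $j$, have no run of this length. In a relator of level greater than $j$, every such run is the middle run of a subword $u_{j+1}(\cdot,\cdot)$, and any two of them are separated by a longer run. Hence $r'$ is a cycle relator of level $j$.

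In both cases, (U3) shows that the five runs are separators of $r'$, so the four enclosed items are items of $r'$. Two consecutive ones among them have the form $u_j(i,\xi_i)$ and $u_j(i+1,\xi_{i+1})$. By (U2), they determine $i$, $\xi$ and $\xi'$. For a transfer relator they also determine $w$, since $\iota_j(w)=\xi'-\xi$. Thus they determine both the relator and their position in it. The two occurrences of $p$ coincide, a contradiction.
\end{claimproof}

By (U1), items have length at most $\ell_j$ and separators have length at most $2j+2\leq2\ell_j$. By Claim~\ref{claim:items}, the piece $p$ meets at most five items and six separators, so
\[
\abs{p}\leq17\ell_j<\lambda K\ell_j\leq\lambda\abs{r}.
\]

Now suppose that $r$ is the generating relator for $d$ and $s$. We call the subwords $a^{e_k}$ its \emph{blocks}, and the subwords $b^d$ and $z_s$ between them its \emph{gaps}.

\begin{claim}\label{claim:blocks}
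The piece $p$ meets at most $2d+2$ blocks of $r$.
\end{claim}

\begin{claimproof}
Assume first that $r'$ is a generating relator. If $p$ meets three blocks, then it contains a whole block $a^{e}$ together with the letters on both sides. Among all generating relators and their inverses, $a^e$ appears exactly once as a maximal power of $a$. Hence the two occurrences of $p$ coincide. This contradiction shows that $p$ meets at most two blocks.

Assume next that $r'$ is a cycle or transfer relator. The part of $p$ outside $z_s$ consists of at most two subwords of $a^{e_1}b^d\cdots b^da^{e_N}$. Let $p'$ be one of them, and suppose it meets $m\geq2$ blocks. As $p'$ is a word in $a$ and $b$, it is a subword of some $w\in\mc W$. Say $w$ represents an element of $H_T$, where $T\subseteq I_{d'}$ and $\abs{T}=d'+1$. Picking one letter of $p'$ in each of the $m$ blocks, we find heights $h,h+d,\ldots,h+(m-1)d$ in $T$. All elements of $T$ are multiples of $d'$, so $d'$ divides $d$. Therefore $m\leq d'+1\leq d+1$, and the claim follows.
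\end{claimproof}

Blocks have length at most $2E_d$ and gaps have length at most $E_d$. By Claim~\ref{claim:blocks},
\[
\abs{p}\leq(2d+2)\cdot2E_d+(2d+3)E_d\leq13dE_d<\lambda N_dE_d\leq\lambda\abs{r}.\qedhere
\]
\end{proof}

\subsection{Displacement in CAT(0) spaces}

The next proposition holds in all dimensions, finite or infinite.

\begin{prop}\label{prop:displacement}
There are constants $B>0$ and $0<\alpha<1$, depending only on $K$, such that the following holds. If $G$ acts on a CAT(0) space $X$ and $o\in X$, then
\[
\dist(o,wo)\leq B\,D_S(o)\,\abs{w}^{\alpha}\qquad\text{for all }w\in\mc W.
\]
In particular, each $H_T$ with $T$ admissible acts on $X$ with sublinear orbits.
\end{prop}

\begin{proof}
Write $\norm{g}=\dist(o,go)$ and $D=D_S(o)$. Let $\beta=2\theta\in(1,2)$, where $\theta$ is the constant from Lemma~\ref{lem:key}. Define
\[
A_j=\Bigg(\frac{1}{K\abs{\Lambda_j}}\sum_{i\in\Z/K}\ \sum_{\xi\in\Lambda_j}\norm{u_j(i,\xi)}^2\Bigg)^{1/2}.
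\]

\begin{claim}\label{claim:recursion}
For all $j\geq0$, we have $A_{j+1}\leq\beta A_j+3(2j+1)D$.
\end{claim}

\begin{claimproof}
Let $v=t^{2j+1}$, so that $\norm{v}\leq(2j+1)D$. For $\xi,\xi'\in\Lambda_j$, consider the points
\[
p_i=u_j(0,\xi_0)\,v\cdots u_j(i-1,\xi_{i-1})\,v\cdot o.
\]
The cycle relator is trivial in $G$, so $p_i$ depends only on $i$ modulo $K$. We have
\begin{align*}
\dist(p_i,p_{i+1})&=\norm{u_j(i,\xi_i)\,v}\leq\norm{u_j(i,\xi_i)}+\norm{v},\\
\dist(p_i,p_{i+2})&=\norm{u_{j+1}(i,(\xi_i,\xi_{i+1}))\,v}\geq\norm{u_{j+1}(i,(\xi_i,\xi_{i+1}))}-\norm{v}.
\end{align*}
Fix $i$, and let $(\xi,\xi')$ be uniformly distributed in $\Lambda_j\times\Lambda_j$. Then $\xi_i$ is uniformly distributed in $\Lambda_j$, and $(\xi_i,\xi_{i+1})$ is uniformly distributed in $\Lambda_{j+1}$. Average the inequality of Lemma~\ref{lem:key} over $(\xi,\xi')$ and take square roots. The triangle inequality in $\ell^2$ gives
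\[
A_{j+1}-\norm{v}\leq\beta\,(A_j+\norm{v}).
\]
Since $\beta<2$, the claim follows.
\end{claimproof}

As $A_0\leq D$, Claim~\ref{claim:recursion} implies that $A_j\leq B_0D\beta^j$, where
\[
B_0=1+3\sum_{k\geq0}(2k+1)\beta^{-k-1}<\infty.
\]

Let $w\in\mc W$, and let $j\geq0$ be minimal with $\abs{w}\leq2^j$. For each $\xi\in\Lambda_j$, the corresponding transfer relator yields
\[
\norm{w}\leq(K+1)(2j+2)D+\sum_{i=0}^{K-1}\norm{u_j(i,\xi_i)}.
\]
If $\xi$ is uniformly distributed in $\Lambda_j$, then so is $\xi'=\xi+\iota_j(w)$. Averaging over $\xi$ and using the Cauchy--Schwarz inequality, we obtain
\[
\norm{w}\leq(K+1)(2j+2)D+KA_j\leq B_1D\beta^j,
\]
where $B_1$ depends only on $K$. Let $\alpha=\log_2\beta$. Since $2^j\leq2\abs{w}$, we have $\beta^j\leq\beta\abs{w}^\alpha$, which proves the inequality with $B=\beta B_1$.

Finally, a product of $n$ generators $y_k^{\pm1}$ of $H_T$ reduces to the empty word or to a word in $\mc W$ of length at most $(2\max T+1)n$. Hence $H_T$ has sublinear orbits.
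\end{proof}

\subsection{The fixed point property}\label{sec:fixed}

\begin{prop}\label{prop:almost}
Every action of $G$ on a complete CAT(0) space of finite dimension has almost fixed points.
\end{prop}

\begin{proof}
Let $G$ act on $X$, where $\dim X\leq d$ and $d\geq1$. Fix $\eps>0$. For $k\in I_d$, the set
\[
C_k=\{x\in X\mid\dist(x,y_kx)\leq\eps\}
\]
is closed, and it is convex by (C2). Let $T\subseteq I_d$ have $d+1$ elements. The group $H_T$ acts with sublinear orbits by Proposition~\ref{prop:displacement}, so it has almost fixed points by Proposition~\ref{prop:sublinear}. Hence $\bigcap_{k\in T}C_k\neq\emptyset$. By (D3), there is a point $x\in\bigcap_{k\in I_d}C_k$. Equation~\eqref{eq:generate} gives $D_S(x)\leq2E_dN_d\,\eps$, and $\eps$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Proposition~\ref{prop:sc}. For part (2), fix $d$ and suppose that no $G_n$ has property $(F_d)$. Then each $G_n$ acts without a fixed point on a complete CAT(0) space $X_n$ of dimension at most $d$. Each relator $r_k$ acts trivially on $X_n$ for all $n\geq k$. By Lemma~\ref{lem:rescale}, the group $G$ acts without almost fixed points on a complete CAT(0) space of dimension at most $d$. This contradicts Proposition~\ref{prop:almost}. Part (3) follows from part (2), because $G$ is a quotient of every $G_n$.
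\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
We may assume that $d\geq1$. Take $\lambda=1/6$, and choose $n$ such that $G_n$ has property $(F_d)$. The presentation of $G_n$ is finite and satisfies $C'(1/6)$, and its relators have length at least $K$. Thus $G_n$ is non-trivial, torsion-free and hyperbolic, and it has geometric dimension at most two. It is not free, since a non-trivial free group acts on a tree without a fixed point. Its geometric dimension is therefore exactly two.

By \cite{Wis04}, the group $G_n$ acts geometrically on a CAT(0) cube complex, so its CAT(0) dimension is finite. As $G_n$ is infinite and has property $(F_d)$, it does not act properly on any complete CAT(0) space of dimension at most $d$. Hence its CAT(0) dimension is larger than $d$.
\end{proof}

\end{document}
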